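\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\renewcommand\hat{\widehat}
\newcommand\dotprod[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Fourier bases and frames for measures of mixed dimension]{Fourier bases and frames for singular measures of mixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lev showed that a measure on $\R^d$, $d\ge2$, with components of different dimensions may have a frame of exponentials, and asked whether this can happen on $\R$. We prove that for every $d\ge1$ there is even an orthonormal basis of exponentials for a measure with any prescribed distribution of dimensions. In fact, every continuous probability measure can be turned into one with such a basis by changing the masses of balls by a factor which grows arbitrarily slowly. In particular every perfect set is the support of a spectral measure, which disproves a conjecture of Kolountzakis and Lai. We also answer Lev's question for self-similar measures, by determining exactly when a finite sum of missing-digit Cantor measures of different dimensions has a Fourier frame.
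\end{abstract}

\maketitle

% ========================================================================

\section{Introduction}

\subsection{}
For a countable set $\Lambda\subset\R^d$, let $E(\Lambda)$ be the system of functions $e_\lambda(x)=e^{2\pi i\dotprod{\lambda}{x}}$, $\lambda\in\Lambda$. It is a \emph{Fourier frame} for a finite positive Borel measure $\mu$ if
\[
A\|f\|^2_{L^2(\mu)}\le\sum_{\lambda\in\Lambda}|\dotprod{f}{e_\lambda}_{L^2(\mu)}|^2\le B\|f\|^2_{L^2(\mu)},\quad f\in L^2(\mu),
\]
for some $0<A,B<\infty$. A probability measure $\mu$ is called \emph{spectral} if some $E(\Lambda)$ is an orthonormal basis in $L^2(\mu)$. Such bases were studied by Fuglede \cite{Fug74} for domains, and the first singular continuous examples are due to Jorgensen and Pedersen \cite{JP98}.

A measure with a Fourier frame has only one non-zero part in its decomposition into discrete, absolutely continuous and singular continuous parts \cite{LW06,HLL13}. It was conjectured that it also cannot have components of different dimensions, see \cite{DL14}. Lev \cite{Lev18} disproved this. He showed that if $\mu,\nu$ are continuous (that is, non-atomic) measures with Fourier frames, then $\mu\times\delta_0+\delta_0\times\nu$ has a Fourier frame too. Measures on unions of subspaces were studied further in \cite{FL18,LLP21,ILLW22}.

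These constructions depend on transversality and require $d\ge2$. Lev asked \cite[Section 5.1]{Lev18} for examples of ``mixed type'' on $\R$, and specifically for two self-similar Cantor measures of different dimensions whose sum has a Fourier frame. Fu and Lai \cite{FL18} found an obstruction, which shows that the Cantor measures with ratios $1/4$ and $1/16$ are not such a pair. Spectral measures on $\R$ with prescribed Hausdorff and other dimensions were constructed in \cite{DS15,WW22}, but they do not have components of different dimensions.

\subsection{}
Our first result is that dimensions can be mixed without any restriction, already on $\R$, and even if the frame is required to be an orthonormal basis. Let $B(x,r)$ denote the open ball with center $x$ and radius $r$. The \emph{local dimension} of a measure $\rho$ at a point $x\in\supp\rho$ is
\[
\dim(\rho,x)=\lim_{r\to0}\frac{\log\rho(B(x,r))}{\log r},
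\]
provided that the limit exists.

\begin{theorem}\label{thm_dim}
Let $d\ge1$, and let $\theta$ be any Borel probability measure on $[0,d]$. There is a singular continuous spectral measure $\rho$ on $[0,1]^d$ such that $\dim(\rho,x)$ exists $\rho$-almost everywhere, and its distribution with respect to $\rho$ is $\theta$.
\end{theorem}

For example, if $0\le\alpha<\beta\le1$ and $0<p<1$, then there is a spectral measure on $[0,1]$ consisting of an $\alpha$-dimensional component of mass $p$ and a $\beta$-dimensional component of mass $1-p$.

\subsection{}
The reason is that spectrality imposes almost no condition on the masses of balls.

\begin{theorem}\label{thm_univ}
Let $\sigma$ be a continuous probability measure on $\R^d$, and let $\omega:[0,\infty)\to(1,\infty)$ be non-decreasing and unbounded. Then there is a singular continuous spectral measure $\rho$ with $\supp\rho=\supp\sigma$, such that
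\begin{equation}\label{eq_balls}
\frac1{\omega(|x|+1/r)}\le\frac{\rho(B(x,r))}{\sigma(B(x,r))}\le\omega(|x|+1/r),\quad x\in\supp\sigma,\ r>0.
\end{equation}
\end{theorem}

If $\omega$ grows logarithmically, then $\rho$ and $\sigma$ have the same upper and lower local dimensions at every point. We will obtain both theorems from a somewhat stronger statement (Theorem~\ref{thm_main}).

The assumption that $\omega$ is unbounded cannot be dropped. Indeed, for bounded $\omega$ the differentiation theorem for measures gives $C^{-1}\sigma\le\rho\le C\sigma$, so an exponential basis for $\rho$ is a Fourier frame for $\sigma$. But there is no Fourier frame for the sum of the arc length on a curve and the area on a curved hypersurface \cite[Theorem 1.2]{Lev18}, for the area on a sphere \cite{ILLW22}, or for the middle-third Cantor measure \cite{DLT26,FSW26}. Theorem~\ref{thm_univ} shows that none of these obstructions is a property of the support or of the local dimensions.

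\begin{cor}\label{cor_supp}
An infinite closed set in $\R^d$ is the support of a spectral measure if and only if it has no isolated points. The measure can then be taken to be singular.
\end{cor}

Kolountzakis and Lai \cite[Conjecture 1]{KL25} proposed a conjecture which, as they showed, would exclude singular spectral measures whose support has positive Lebesgue measure. That conjecture is therefore false (see Section~\ref{sec_KL}).

\subsection{}
The construction behind these results does not produce self-similar measures, so Lev's specific question needs a different argument. Let $b\ge3$ be an integer, and let $D\subset\{0,1,\dots,b-1\}$ with $2\le\#D<b$. By the \emph{Cantor measure} with base $b$ and digit set $D$ we mean the distribution of $\sum_{l\ge1}X_lb^{-l}$, where the digits $X_l$ are independent and uniformly distributed in $D$. Its local dimension is $\log\#D/\log b$ everywhere on its support. We write $\hat\mu(t)=\int e_{-t}\,d\mu$.

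\begin{theorem}\label{thm_cantor}
Let $\mu_1,\dots,\mu_m$ $(m\ge2)$ be Cantor measures of pairwise different dimensions, with bases $b_1,\dots,b_m$. Then $\mu_1+\dots+\mu_m$ has a Fourier frame if and only if, for every $i$, the measure $\mu_i$ has a Fourier frame and
\begin{equation}\label{eq_crit}
\text{there is $k\in\Z$ such that $|\hat\mu_i(k)|>|\hat\mu_j(k)|$ for all $j\ne i$.}
\end{equation}
Condition \eqref{eq_crit} holds automatically if $\log b_j/\log b_i$ is irrational for all $j\ne i$.
\end{theorem}

Let $\nu_b$ be the Cantor measure with base $b$ and digits $\{0,1\}$. It is spectral for even $b$ \cite{JP98}, and has no Fourier frame for odd $b$ \cite{DLT26,FSW26}. Using these two facts we can make the criterion explicit for this family.

\begin{cor}\label{cor_bern}
Let $b_1,\dots,b_m\ge3$ be distinct integers. Then $\nu_{b_1}+\dots+\nu_{b_m}$ has a Fourier frame if and only if all the $b_j$ are even and none of them is an integer power of another.
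\end{cor}

Thus $\nu_4+\nu_6$ and $\nu_4+\nu_8$ have Fourier frames, which answers Lev's question affirmatively. The corollary also recovers the result of \cite{FL18} that $\nu_4+\nu_{16}$ has none.

% ========================================================================

\section{Mixed type measures with an orthonormal basis}

In this section we build the measure and its basis together, one frequency at a time. The construction is modeled on Riesz products (see \cite{GM79}). The difference is that the coefficient in each factor is a function, namely the part of a test function which the exponentials chosen so far have failed to capture.

\subsection{}
Fix a Borel function $\tau:\R^d\to\R$. A probability measure $\mu$ on $\R^d$ has a disintegration $\mu=\int\mu_y\,d\theta(y)$, where $\theta=\tau_*\mu$ is the distribution of $\tau$, and the probability measure $\mu_y$ is carried by $\tau^{-1}(y)$ for $\theta$-a.e.\ $y$. We say that $\mu$ is \emph{$\tau$-continuous} if $\theta$-a.e.\ $\mu_y$ has no atoms. Let $\N=\{1,2,\dots\}$.

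\begin{theorem}\label{thm_main}
Let $\sigma$ be a $\tau$-continuous probability measure on $\R^d$, and let $\omega$ be as in Theorem~\ref{thm_univ}. Then there is a singular continuous probability measure $\rho$ such that $\supp\rho=\supp\sigma$, $\tau_*\rho=\tau_*\sigma$, the estimate \eqref{eq_balls} holds, and $L^2(\rho)$ has an orthonormal basis $E(\Lambda)$ with $\Lambda\subset\{0\}\cup\N^d$.
\end{theorem}

Taking $\tau$ to be constant gives Theorem~\ref{thm_univ}.

\subsection{}
In the next two lemmas $\mu$ is a $\tau$-continuous probability measure, and
\[
Mf(x)=\int f\,d\mu_{\tau(x)}
\]
is the conditional expectation given $\tau$. It is an orthogonal projection in $L^2(\mu)$, it preserves integrals, and $\sup|Mf|\le\sup|f|$. The first lemma is a variant of Wiener's lemma.

\begin{lem}\label{lem_wiener}
There is a sequence $k_n\in\N^d$, $|k_n|\to\infty$, such that for every $h\in L^2(\mu)$ and $s\in\{\pm1,\pm2\}$,
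\[
\|M(he_{sk_n})\|_{L^2(\mu)}\to0,\qquad \sup_U\Big|\int_Uhe_{sk_n}\,d\mu\Big|\to0,
\]
where $U$ runs over all open balls.
\end{lem}

\begin{proof}
We have
\[
\|M(he_{sk})\|^2=\iiint h(x)\overline{h(x')}\,e_{sk}(x-x')\,d\mu_y(x)\,d\mu_y(x')\,d\theta(y).
\]
The average of $e_{sk}(x-x')$ over $k\in\{1,\dots,N\}^d$ tends to zero unless $s(x-x')\in\Z^d$. The exceptional set is null, since a.e.\ $\mu_y$ is continuous. By dominated convergence, the averages of $\|M(he_{sk})\|^2$ tend to zero. So if $\{h_j\}$ is dense in $L^2(\mu)$, we can choose $k_n$ with $|k_n|>n$ and $\|M(h_je_{sk_n})\|<1/n$ for $j\le n$ and all four values of $s$. The first assertion follows, because the maps $h\mapsto M(he_{sk})$ are contractions.

In particular $e_{sk_n}\to0$ weakly in $L^2(\mu)$. Weak convergence is uniform on compact sets, so it remains to check that the functions $h\1_U$ form a relatively compact set in $L^2(\mu)$. For this it is enough that every sequence of indicators of balls has a pointwise convergent subsequence.

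A ball is the set where a quadratic polynomial is positive. We claim that if $p_n$ belong to a finite-dimensional space of real functions on any set, then $\operatorname{sign}p_n$ converges pointwise along a subsequence. This is clear if infinitely many $p_n$ are zero. Otherwise, after normalizing and passing to a subsequence, $p_n\to p\ne0$. The signs converge where $p\ne0$. The restriction of the space to $\{p=0\}$ has smaller dimension, so the claim follows by induction.
\end{proof}

The second lemma changes the measure so that a new exponential imitates a given small function $u$, while finitely many given integrals stay exactly the same.

\begin{lem}\label{lem_step}
Let $V$ be a finite family of bounded Borel functions, let $u$ be a Borel function with $|u|\le1/10$, and let $\eps>0$. There exist $\lambda\in\N^d$ and a Borel function $F$, with $1/2\le F\le2$ and $MF=1$ a.e., such that
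\begin{align}
\int vF\,d\mu&=\int v\,d\mu,&&v\in V,\label{eq_s1}\\
\int v\,\overline{e_\lambda}\,F\,d\mu&=\int v\,\overline u\,d\mu,&&v\in V,\label{eq_s2}\\
\Big|\int_U(F-1)\,d\mu\Big|&\le\eps&&\text{for every open ball $U$.}\label{eq_s3}
\end{align}
\end{lem}

\begin{proof}
Both identities are linear in $v$, so we may replace $V$ by the real span of the real and imaginary parts of its elements. Let $Q=I-M$. Choose $v_1,\dots,v_p\in V$ and $w_1,\dots,w_q\in QV$ which form orthonormal bases of the images of $V$ and $QV$ in $L^2(\mu)$. We let $\lambda$ tend to infinity along the sequence from Lemma~\ref{lem_wiener}.

Put $c_\lambda=\sqrt2\operatorname{Re}e_\lambda$ and $s_\lambda=\sqrt2\operatorname{Im}e_\lambda$, and consider the real functions
\begin{equation}\label{eq_system}
w_l,\quad Q(v_jc_\lambda),\quad Q(v_js_\lambda)\qquad(1\le l\le q,\ 1\le j\le p).
\end{equation}
They are bounded uniformly in $\lambda$, and are annihilated by $M$. By Lemma~\ref{lem_wiener}, the functions $M(v_jc_\lambda)$, $M(v_js_\lambda)$ tend to zero in norm, while $c_\lambda$, $s_\lambda$, $c_\lambda^2-1$, $s_\lambda^2-1$, $c_\lambda s_\lambda$ tend to zero weakly. Hence the Gram matrix of \eqref{eq_system} tends to the identity.

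We look for $F=1+G$, where $G$ is real and $MG=0$. Then $\int Gf\,d\mu=\int G\,Qf\,d\mu$ for every $f\in L^2(\mu)$. So \eqref{eq_s1} and \eqref{eq_s2} are equivalent to
\begin{equation}\label{eq_linear}
\int Gw_l\,d\mu=0,\qquad \int G\,Q(v_j\overline{e_\lambda})\,d\mu=\int v_j(\overline u-\overline{e_\lambda})\,d\mu
\end{equation}
for all $l$ and $j$. After separating real and imaginary parts, these equations simply prescribe the inner products of $G$ with the functions \eqref{eq_system}.

Let $G_0=Q(\overline ue_\lambda+u\overline{e_\lambda})$. This function is real, $|G_0|\le2/5$, and it differs from $\overline ue_\lambda+u\overline{e_\lambda}$ by $o(1)$ in $L^2(\mu)$. By Lemma~\ref{lem_wiener}, $G_0$ satisfies \eqref{eq_linear} up to errors which are $o(1)$, and $\sup_U|\int_UG_0\,d\mu|\to0$. Since the Gram matrix tends to the identity, the errors can be removed by adding a real linear combination $G_1$ of the functions \eqref{eq_system} whose coefficients are $o(1)$. Then $\sup|G_1|\to0$, and $F=1+G_0+G_1$ has all the required properties when $\lambda$ is far enough along the sequence.
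\end{proof}

The measure $F\mu$ has conditional measures $F\mu_y$. Hence it is again a $\tau$-continuous probability measure, and $\tau_*(F\mu)=\tau_*\mu$.

\subsection{}
We now iterate Lemma~\ref{lem_step}.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Take a countable family of continuous, compactly supported functions, bounded by $1$, whose span is uniformly dense in $C_0(\R^d)$. Arrange it in a sequence $f_1,f_2,\dots$ by placing the $i$-th function at all the odd multiples of $2^{i-1}$. Then for each $f$ in the family,
\begin{equation}\label{eq_harm}
\sum_{n:\,f_n=f}\frac1n=\infty.
\end{equation}
Let $L=\log\omega$, and choose $T_n\uparrow\infty$ with $L(T_n)\ge2n\log2$. By compactness there is $\delta_n>0$ such that $\sigma(B(x,r))\ge\delta_n$ whenever $x\in\supp\sigma$ and $|x|+1/r\le T_n$. Set
\[
\eps_n=\min\{2^{-n},\,2^{-2n-1}\delta_nL(0)\}.
\]

\emph{Step 1: the construction.} Start with $\rho_1=\sigma$ and $\lambda_1=0$. Suppose that $\rho_n$ is a $\tau$-continuous probability measure and that $e_{\lambda_1},\dots,e_{\lambda_n}$ are orthonormal in $L^2(\rho_n)$. Define
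\[
g_n=f_n-\sum_{j=1}^n\dotprod{f_n}{e_{\lambda_j}}_{L^2(\rho_n)}\,e_{\lambda_j},\qquad u_n=\frac{g_n}{20\sqrt n}.
\]
The inequalities of Cauchy--Schwarz and Bessel give $|g_n|\le1+\sqrt n$ everywhere, so $|u_n|\le1/10$. By Lusin's theorem there is a compact set $K_n$ with $\rho_n(K_n)>1-1/n$ such that $\tau|_{K_n}$ is continuous. Let $V_n$ consist of the functions
\[
e_{\lambda_j}\overline{e_{\lambda_l}},\quad f_j\overline{e_{\lambda_l}},\quad|f_j|^2,\quad\1_{K_j}\qquad(1\le j,l\le n).
\]
Since $\lambda_1=0$, this family includes $e_{\lambda_j}$ and $f_j$ for $j\le n$.

Apply Lemma~\ref{lem_step} to $\rho_n,V_n,u_n,\eps_n$. Denote the resulting frequency and function by $\lambda_{n+1}$ and $F_n$, and put $\rho_{n+1}=F_n\rho_n$. By \eqref{eq_s2},
\begin{gather}
\dotprod{e_{\lambda_j}}{e_{\lambda_{n+1}}}_{L^2(\rho_{n+1})}=\dotprod{e_{\lambda_j}}{u_n}_{L^2(\rho_n)}=0\quad(j\le n),\notag\\
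\dotprod{f_n}{e_{\lambda_{n+1}}}_{L^2(\rho_{n+1})}=\dotprod{f_n}{u_n}_{L^2(\rho_n)}=\frac{\|g_n\|^2_{L^2(\rho_n)}}{20\sqrt n}.\label{eq_gain}
\end{gather}
Together with \eqref{eq_s1}, this shows that $e_{\lambda_1},\dots,e_{\lambda_{n+1}}$ are orthonormal in $L^2(\rho_{n+1})$, so the induction continues. Since the families $V_n$ increase, we have
\begin{equation}\label{eq_frozen}
\int v\,d\rho_N=\int v\,d\rho_n,\qquad v\in V_n,\ N\ge n.
\end{equation}

\emph{Step 2: the limit measure.} By \eqref{eq_s3}, the numbers $\rho_n(U)$ converge uniformly over all open balls $U$. Hence $\{\rho_n\}$ is tight. The integrals of each $f_j$ are eventually constant, so $\rho_n$ converges weakly to a probability measure $\rho$, supported in $\supp\sigma$.

For fixed $x$, the function $r\mapsto\lim_n\rho_n(B(x,r))$ is left continuous, being a uniform limit of such functions. By weak convergence it equals the left continuous function $\rho(B(x,r))$ for all but countably many $r$. Therefore $\rho_n(U)\to\rho(U)$ for every open ball.

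Now let $U=B(x,r)$, $x\in\supp\sigma$, and $t=|x|+1/r$. The quantity $|\log(\rho_{n+1}(U)/\rho_n(U))|$ never exceeds $\log2$. If $T_n\ge t$, then both masses are at least $2^{-n}\delta_n$, so this quantity is at most $2^n\eps_n/\delta_n\le2^{-n-1}L(0)$. If $N$ is the number of indices with $T_n<t$, then $N\log2\le L(t)/2$. Thus
\[
\Big|\log\frac{\rho(U)}{\sigma(U)}\Big|\le N\log2+\frac{L(0)}2\le L(t).
\]
This is \eqref{eq_balls}, and it implies that $\supp\rho=\supp\sigma$.

Let $\theta=\tau_*\sigma$, so that $\tau_*\rho_N=\theta$ for all $N$. If $C\subset\R$ is closed, then $K_n\cap\tau^{-1}(C)$ is compact. Weak convergence and \eqref{eq_frozen} with $v=\1_{K_n}$ give
\[
\rho(\tau^{-1}(C))\ge\limsup_{N\to\infty}\rho_N(K_n\cap\tau^{-1}(C))\ge\theta(C)-\frac1n.
\]
By regularity $\tau_*\rho\ge\theta$. Both are probability measures, so they are equal.

\emph{Step 3: the basis.} Let $\Lambda=\{\lambda_n\}$. For continuous $v$, the identity \eqref{eq_frozen} remains true with $\rho$ in place of $\rho_N$. Hence $E(\Lambda)$ is orthonormal in $L^2(\rho)$.

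Fix a function $f$ from our family, and let $\Delta$ be its squared distance in $L^2(\rho)$ from the span of $E(\Lambda)$. Whenever $f_n=f$, we have by \eqref{eq_frozen}
\[
\|g_n\|^2_{L^2(\rho_n)}=\|f\|^2_{L^2(\rho)}-\sum_{j=1}^n|\dotprod{f}{e_{\lambda_j}}_{L^2(\rho)}|^2\ge\Delta.
\]
Since $f_n\overline{e_{\lambda_{n+1}}}\in V_{n+1}$, it follows from \eqref{eq_gain} that $\dotprod{f}{e_{\lambda_{n+1}}}_{L^2(\rho)}\ge\Delta/(20\sqrt n)$. Bessel's inequality now yields
\[
1\ge\|f\|^2_{L^2(\rho)}\ge\frac{\Delta^2}{400}\sum_{n:\,f_n=f}\frac1n.
\]
By \eqref{eq_harm} we get $\Delta=0$. Our family spans a dense subspace of $L^2(\rho)$, so $E(\Lambda)$ is an orthonormal basis.

\emph{Step 4: the type of $\rho$.} As $\Lambda$ is infinite, Bessel's inequality for $\1_{\{x\}}$ shows that $\rho$ has no atoms. Suppose that $\rho$ is not singular. Then there is a Borel set $S$ with $\rho(S)>0$ such that $\1_S\,d\rho=\phi\,dx$, where $\phi\in L^1\cap L^2(\R^d)$. Parseval's identity for $\1_Se_{-t}$ reads
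\[
\sum_{\lambda\in\Lambda}|\hat\phi(\lambda+t)|^2=\rho(S).
\]
Integrating over $t\in[N,N+1)^d$ and using $\Lambda\subset\{0\}\cup\N^d$, we obtain $\rho(S)\le\int_{[N,\infty)^d}|\hat\phi|^2$. This is impossible for large $N$.
\end{proof}

\subsection{}
To deduce Theorem~\ref{thm_dim} we only need some measure, not necessarily spectral, with the given distribution of dimensions.

\begin{proof}[Proof of Theorem~\ref{thm_dim}]
For $\alpha\in[0,d]$, let $S_\alpha$ be the set of $j\in\N$ such that $j$ is a square or $\lfloor j\alpha/d\rfloor>\lfloor(j-1)\alpha/d\rfloor$. Then
\[
N_\alpha(n):=\#(S_\alpha\cap[1,n])=n\alpha/d+O(\sqrt n).
\]
Let $\sigma_\alpha$ be the distribution of $\sum_{j\in S_\alpha}2^{-j}X_j$, where the $X_j$ are independent and uniform in $\{0,1\}^d$. It is a continuous measure on $[0,1]^d$, since $S_\alpha$ is infinite. Put $\sigma=\int\sigma_\alpha\,d\theta(\alpha)$.

Let $I_n(\alpha)$ be the set of $\beta\in[0,d]$ with $\lfloor j\beta/d\rfloor=\lfloor j\alpha/d\rfloor$ for all $j\le n$. For $\beta\in I_n(\alpha)$, the sum over $j\in S_\beta\cap[1,n]$ is uniformly distributed on one and the same set of $2^{dN_\alpha(n)}$ points of $2^{-n}\Z^d$, and the rest of the sum lies in $[0,2^{-n}]^d$. Hence, for $x\in\supp\sigma_\alpha$ and $r_n=2\sqrt d\,2^{-n}$,
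\begin{equation}\label{eq_twosided}
\sigma(B(x,r_n))\ge\theta(I_n(\alpha))\,2^{-dN_\alpha(n)},\qquad\sigma_\alpha(B(x,r_n))\le C_d\,2^{-dN_\alpha(n)}.
\end{equation}

The sets $I_n(\alpha)$ partition $[0,d]$ into at most $2n^2$ intervals. By the Borel--Cantelli lemma, for $\theta$-a.e.\ $\alpha$ we have $\theta(I_n(\alpha))\ge n^{-4}$ for all large $n$. Also, by the differentiation theorem \cite[Theorem 2.12]{Mat95}, the ratio $\sigma(B(x,r))/\sigma_\alpha(B(x,r))$ has a finite limit as $r\to0$ for $\sigma_\alpha$-a.e.\ $x$. So \eqref{eq_twosided} shows that for $\theta$-a.e.\ $\alpha$, we have $\dim(\sigma,x)=\alpha$ at $\sigma_\alpha$-a.e.\ point $x$.

Define $\tau(x)=\dim(\sigma,x)$ where this exists and is finite, and $\tau(x)=-1$ elsewhere. This is a Borel function. We have shown that $\tau_*\sigma=\theta$ and that the $\sigma_\alpha$ are the conditional measures of $\sigma$, so $\sigma$ is $\tau$-continuous. Apply Theorem~\ref{thm_main} with $\omega(t)=\log(3+t)$. By \eqref{eq_balls}, $\dim(\rho,x)=\tau(x)$ wherever $\tau(x)\ge0$. Since $\tau_*\rho=\theta$, the theorem follows.
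\end{proof}

\subsection{}\label{sec_KL}
Corollary~\ref{cor_supp} is also immediate. A spectral measure with infinite support has an infinite basis. As in Step 4 it has no atoms, so its support has no isolated points. Conversely, every non-empty perfect set is the support of a continuous probability measure, and Theorem~\ref{thm_univ} applies.

The conjecture in \cite{KL25} says that if $E(\Lambda)$ is a tight frame for $\rho$, then the support of the Fourier transform of $\delta_\Lambda=\sum_{\lambda\in\Lambda}\delta_\lambda$ can meet $\supp\rho-\supp\rho$ only at the origin. Take $\rho$ and $\Lambda$ from Theorem~\ref{thm_main}, with $\sigma$ the Lebesgue measure on $[0,1]$. The distribution $\hat{\delta_\Lambda}$ is $1$-periodic. If it vanished on $(0,1)$, then $\1_\Lambda$ would agree on $\Z$ with a polynomial. This is impossible, since $\Lambda$ is non-empty and contains no negative integers. So the conjecture fails even in the interior of $\supp\rho-\supp\rho=[-1,1]$.

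% ========================================================================

\section{Fourier frames from weak limits of exponentials}

From now on the measures are given and may not be changed. In this section we show that a sum of measures has a Fourier frame if its components have frames and can be told apart by exponentials of high frequency.

\subsection{}
The precise statement is as follows.

\begin{theorem}\label{thm_sum}
Let $\mu_1,\dots,\mu_m$ $(m\ge2)$ be non-zero finite measures on $\R^d$, each having a Fourier frame. Suppose that for every $i$ there is a sequence $t_n\in\R^d$, $|t_n|\to\infty$, such that $e_{t_n}$ converges weakly in each $L^2(\mu_j)$ to a constant $c_{ij}$, where
\[
|c_{ij}|<|c_{ii}|\quad(j\ne i).
\]
Then $\rho=\mu_1+\dots+\mu_m$ has a Fourier frame.
\end{theorem}

This contains Lev's theorem on $\mu\times\delta_0+\delta_0\times\nu$. Indeed, take $t_n=(0,k_n)$, where $e_{k_n}\to0$ weakly in $L^2(\nu)$ (Lemma~\ref{lem_wiener}). This gives $c_{11}=1$ and $c_{12}=0$, and the case $i=2$ is symmetric.

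\subsection{}
For a finite measure $\rho$, let $W(\rho)$ be the set of weak limits in $L^2(\rho)$ of sequences $e_{t_n}$ with $|t_n|\to\infty$. Such limits are familiar from the theory of generalized characters, see \cite{GM79}. They satisfy $|\chi|\le1$ a.e. The weak topology is metrizable on bounded sets, so $W(\rho)$ is weakly closed. It is also invariant under multiplication by any $e_t$. It follows that $W(\rho)$ is closed under products.

The next lemma combines the idea of repeating the elements of a frame, which comes from \cite{Lev18}, with that of moving frequencies far apart, which was used in \cite{DHL13} to construct sparse bases.

\begin{lem}\label{lem_weak}
If $L^2(\rho)$ has a frame $\{\chi_n\}$ consisting of elements of $W(\rho)$, repetitions allowed, then $\rho$ has a Fourier frame.
\end{lem}

\begin{proof}
We may assume that $\rho$ is a probability measure. By repeating every $\chi_n$ the same large number of times, we may also assume that the frame bounds $A,B$ satisfy $A>5$. Using the definition of $W(\rho)$, choose inductively distinct points $\lambda_n$ such that the functions $w_n=e_{\lambda_n}-\chi_n$ satisfy
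\[
|\dotprod{w_n}{w_l}|\le4^{-n}\quad(l<n).
\]
Since $\|w_n\|^2\le4$, the absolute values in each row of the Gram matrix of $\{w_n\}$ sum to at most $5$. By Schur's test this matrix has norm at most $5$, so $\sum_n|\dotprod{f}{w_n}|^2\le5\|f\|^2$ for all $f$. The triangle inequality in $\ell^2$ shows that $\{e_{\lambda_n}\}$ is a frame with bounds $(\sqrt A-\sqrt5)^2$ and $(\sqrt B+\sqrt5)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sum}]
Suppose that a positive measure $\nu$ is dominated by both $\mu_i$ and $\mu_j$, where $i\ne j$. Along the $i$-th sequence, $\int e_{t_n}\,d\nu$ tends both to $c_{ii}\nu(\R^d)$ and to $c_{ij}\nu(\R^d)$, so $\nu=0$. Hence the measures $\mu_j$ are carried by disjoint Borel sets $Y_j$, and
\[
\chi_i:=\sum_jc_{ij}\1_{Y_j}\in W(\rho).
\]

Let $E(\Lambda_i)$ be a frame for $\mu_i$. The functions $e_\lambda\1_{Y_i}$, where $1\le i\le m$ and $\lambda\in\Lambda_i$, form a frame in $L^2(\rho)$, with lower bound $A$, say. As $p\to\infty$ we have $c_{ii}^{-p}\chi_i^p\to\1_{Y_i}$ in $L^2(\rho)$. We can therefore choose positive integers $p=p(i,\lambda)$ such that the functions $\psi_{i,\lambda}=c_{ii}^{-p}\chi_i^pe_\lambda$ satisfy
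\[
\sum_{i,\lambda}\|\psi_{i,\lambda}-e_\lambda\1_{Y_i}\|^2_{L^2(\rho)}<A.
\]
By the Cauchy--Schwarz and triangle inequalities, $\{\psi_{i,\lambda}\}$ is again a frame.

Now replace each $\psi_{i,\lambda}$ by $\lceil|c_{ii}|^{-2p}\rceil$ copies of the function $\chi_i^pe_\lambda\in W(\rho)$. Since $|c_{ii}|\le1$, this multiplies each term of the frame sum by a number between $1$ and $2$. We obtain a frame consisting of elements of $W(\rho)$, and Lemma~\ref{lem_weak} completes the proof.
\end{proof}

% ========================================================================

\section{Fourier frames for sums of Cantor measures}

In this section we prove Theorem~\ref{thm_cantor} and Corollary~\ref{cor_bern}.

\subsection{}
A Cantor measure $\mu$ with base $a$ and digit set $D$ satisfies
\[
\hat\mu(t)=\prod_{l\ge1}P(ta^{-l}),\qquad P(\xi)=\frac1{\#D}\sum_{r\in D}e^{-2\pi ir\xi}.
\]
By grouping the digits into blocks, we may also regard $\mu$ as a Cantor measure with base $a^q$, for any $q\in\N$. Since $\mu$ is not the Lebesgue measure on $[0,1]$, there is an integer $k\ne0$ with $\hat\mu(k)\ne0$.

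The second part of the next lemma is a weak form of the estimates behind the theorems of Cassels \cite{Cas59} and Schmidt \cite{Sch60} on normal numbers. We include the short proof.

\begin{lem}\label{lem_limits}
Let $\mu$ be a Cantor measure with base $a$, and let $b\ge2$ and $k\ne0$ be integers.
\begin{enumerate}
\item[(i)] If $b$ is an integer power of $a$, then $e_{kb^n}$ converges weakly in $L^2(\mu)$ to the constant $\hat\mu(-k)$.
\item[(ii)] If $\log b/\log a$ is irrational, then $\frac1N\sum_{n=1}^N|\dotprod{h}{e_{kb^n}}|^2\to0$ for every $h\in L^2(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
By density, it is enough to test against functions $h$ with $|h|\le1$ which depend only on the first $q$ digits, for some $q$. In case (i), for $n\ge q$ the function $e_{kb^n}$ is independent of these digits and has mean $\hat\mu(-k)$, which proves the assertion.

In case (ii), write $|k|b^n=a^{l_n}\xi_n$ with $l_n\in\Z$ and $1/a\le\xi_n<1$. Fix $s\in\N$, and put $R(\xi)=\prod_{l=0}^{s-1}|P(a^l\xi)|^2$. By the independence of the digits, as soon as $l_n\ge q+s$ we have
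\[
|\dotprod{h}{e_{kb^n}}|^2\le\prod_{l>q}|P(kb^na^{-l})|^2\le R(\xi_n).
\]
The sequence $\log_a\xi_n$ is equidistributed in $[-1,0)$, so the averages of $R(\xi_n)$ tend to
\[
\int_{1/a}^1\frac{R(\xi)}{\xi\log a}\,d\xi\le\frac a{\log a}\int_0^1R(\xi)\,d\xi=\frac a{\log a}\,(\#D)^{-s}.
\]
The last equality is Parseval's identity. It remains to let $s\to\infty$.
\end{proof}

\subsection{}\label{sec_suff}
Let $\mu_1,\dots,\mu_m$ be as in Theorem~\ref{thm_cantor}, with dimensions $\alpha_1,\dots,\alpha_m$. Fix $i$, and let $J$ be the set of $j\ne i$ for which $\log b_j/\log b_i$ is rational. The bases $b_j$, $j\in J\cup\{i\}$, have a common power $b$, and we regard the corresponding measures as Cantor measures with base $b$. Condition \eqref{eq_crit} implies that
\begin{equation}\label{eq_critJ}
\begin{gathered}
\text{there is an integer $k\ne0$ such that $\hat\mu_i(k)\ne0$}\\
\text{and $|\hat\mu_i(k)|>|\hat\mu_j(k)|$ for all $j\in J$.}
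\end{gathered}
\end{equation}

Suppose that \eqref{eq_critJ} holds. Apply Lemma~\ref{lem_limits}(ii) to a countable dense subset of each $L^2(\mu_j)$ with $j\notin J\cup\{i\}$. As in the proof of Lemma~\ref{lem_wiener}, we find a subsequence $\{t_n\}$ of $\{kb^n\}$ such that $e_{t_n}\to0$ weakly in all these spaces. For $j\in J\cup\{i\}$, the weak limit of $e_{t_n}$ in $L^2(\mu_j)$ is $\hat\mu_j(-k)$, by Lemma~\ref{lem_limits}(i).

Thus the hypothesis of Theorem~\ref{thm_sum} holds for the index $i$. This proves the sufficiency part of Theorem~\ref{thm_cantor}. We also see that the integer $t_n$ satisfies \eqref{eq_crit} for large $n$, so \eqref{eq_crit} and \eqref{eq_critJ} are equivalent. In particular \eqref{eq_crit} holds if $J$ is empty, which is the last assertion of the theorem.

\subsection{}
We turn to the necessity of \eqref{eq_crit}, keeping the notation $i$, $J$, $b$.

\begin{lem}\label{lem_mean}
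If \eqref{eq_crit} fails for $i$, then there are a non-empty set $J'\subset J$ and numbers $p_j>0$ $(j\in J')$ with sum $1$, such that
\begin{equation}\label{eq_mean}
|\hat\mu_i(k)|\le\prod_{j\in J'}|\hat\mu_j(k)|^{p_j},\quad k\in\Z.
\end{equation}
\end{lem}

\begin{proof}
Take the closure of the set of vectors $(|\hat\mu_j(k)|)_{j\in J\cup\{i\}}$, $k\in\Z$, and let $S$ consist of the elements $s$ of this closure with $s_i>0$. By Lemma~\ref{lem_limits}(i),
\[
\hat\mu_j(k'+kb^n)\to\hat\mu_j(k')\,\hat\mu_j(k),\qquad j\in J\cup\{i\},
\]
so $S$ is closed under coordinatewise products. Since \eqref{eq_critJ} fails, $J$ is non-empty and
\begin{equation}\label{eq_max}
s_i\le\max_{j\in J}s_j,\quad s\in S.
\end{equation}

Let $J_1$ be the set of $j\in J$ such that $s_j>0$ for all $s\in S$. By taking a product we find $z\in S$ with $z_j=0$ for all $j\in J\setminus J_1$. Applying \eqref{eq_max} to $z$ shows that $J_1$ is non-empty. Applying it to $zs^N$, taking $N$-th roots and letting $N\to\infty$, we get $s_i\le\max_{j\in J_1}s_j$ for all $s\in S$.

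The vectors $(\log(s_i/s_j))_{j\in J_1}$, $s\in S$, therefore form an additive semigroup which misses the open positive orthant. Their convex combinations with rational coefficients miss it as well, and by continuity so does their convex hull. By the separation theorem there are $p_j\ge0$ with sum $1$ such that $\sum_{j\in J_1}p_j\log(s_i/s_j)\le0$ on $S$. This gives \eqref{eq_mean} with $J'=\{j:p_j>0\}$.
\end{proof}

Put $\bar\alpha=\sum_{j\in J'}p_j\alpha_j$. We will show that \eqref{eq_mean} forces $\alpha_i>\bar\alpha$, while a Fourier frame for the sum would force $\alpha_i\le\bar\alpha$.

\begin{lem}\label{lem_strict}
If \eqref{eq_mean} holds, then $\alpha_i>\bar\alpha$.
\end{lem}

\begin{proof}
Let $P_j$ be the polynomial associated with $\mu_j$ in base $b$, and put $g_j=b^{\alpha_j-1}|P_j|^2$. There are $b^{\alpha_j}$ digits and they are distinct modulo $b$, so
\[
\sum_{r=0}^{b-1}g_j\Big(\frac{\xi+r}b\Big)=1,\qquad0\le g_j\le g_j(0)=b^{\alpha_j-1}.
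\]
Let $G=\prod_{j\in J'}g_j^{p_j}$, so that $G\le\kappa:=b^{\bar\alpha-1}<1$. Define
\[
G_n(\xi)=\prod_{l=1}^nG(\xi b^{-l}),\qquad\Phi_n(\xi)=\sum_{k=0}^{b^n-1}G_n(\xi+k).
\]
The functions $\Phi_n$ are continuous and $1$-periodic, and
\begin{equation}\label{eq_rec}
\Phi_{n+q}(\xi)=\sum_{k=0}^{b^n-1}G_n(\xi+k)\,\Phi_q\Big(\frac{\xi+k}{b^n}\Big).
\end{equation}
The inequality of the arithmetic and geometric means gives $\Phi_1\le1$, and hence $\Phi_n\le1$ for all $n$.

The Fej\'er kernel $K_N=\sum_{|k|<N}(1-|k|/N)e_k$ is non-negative, and $K_N(x)\ge4N/\pi^2$ for $|x|\le1/(2N)$. Take $N=b^n$. The pairs $(x,y)$ which share their first $n+1$ digits satisfy $|x-y|\le1/(2N)$, and have $(\mu_i\times\mu_i)$-measure $b^{-(n+1)\alpha_i}$. Using also \eqref{eq_mean}, we obtain
\[
c\,b^{n(1-\alpha_i)}\le\frac12\iint K_N(x-y)\,d\mu_i(x)\,d\mu_i(y)\le\sum_{k=0}^{b^n-1}|\hat\mu_i(k)|^2\le b^{n(1-\bar\alpha)}\Phi_n(0),
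\]
where $c>0$ does not depend on $n$. Thus $\alpha_i\ge\bar\alpha$. If $J'$ has one element, the inequality is strict because the dimensions are different. Otherwise it is enough to show that $\Phi_n(0)\to0$.

So let $j,j'\in J'$ be distinct. The trigonometric polynomials $g_j$ and $g_{j'}$ differ at the origin, and $\Phi_1(\xi)=1$ requires $g_j(\xi/b)=g_{j'}(\xi/b)$. Hence the set $Z=\{\xi\in[0,1):\Phi_1(\xi)=1\}$ is finite. Fix $n$ with $\kappa^n\,\#Z<1$.

Suppose that $\Phi_{n+1}(\xi)=1$ for some $\xi\in[0,1)$. By \eqref{eq_rec} with $q=1$, the weights $G_n(\xi+k)$ then sum to $1$, and they vanish unless $(\xi+k)/b^n\in Z$. This is impossible, since each weight is at most $\kappa^n$. Hence $\max\Phi_{n+1}<1$. By \eqref{eq_rec} the numbers $\max\Phi_q$ are submultiplicative, so they tend to zero.
\end{proof}

\subsection{}
The opposite inequality rests on the fact that the dimension of a Cantor measure can be read from any of its Fourier frames. Let $w(t)=(1+t^2)^{-1}$, and define
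\[
H_\mu(t)=\sum_{k\in\Z}w(t-k)\,|\hat\mu(k)|^2.
\]

\begin{lem}\label{lem_count}
Let $\mu$ be a Cantor measure with base $b$ and dimension $\alpha$, and let $E(\Lambda)$ be a frame in $L^2(\mu)$. Then there is a constant $C$ such that
\[
C^{-1}b^{n\alpha}\le\sum_{\lambda\in\Lambda}H_\mu(b^{-n}\lambda)\le C\,b^{n\alpha},\quad n\ge1.
\]
\end{lem}

\begin{proof}
Let $I=[x_0,x_0+b^{-n}]$ be the interval determined by some choice of the first $n$ digits. Given $h\in L^2(\mu)$, put $f(x)=h(b^n(x-x_0))\1_I(x)$. By self-similarity,
\[
\|f\|^2=b^{-n\alpha}\|h\|^2,\qquad|\dotprod{f}{e_\lambda}|=b^{-n\alpha}\,|\hat{h\mu}(b^{-n}\lambda)|.
\]
So the frame inequalities for $f$ become
\begin{equation}\label{eq_scaled}
A\,b^{n\alpha}\|h\|^2\le\sum_{\lambda\in\Lambda}|\hat{h\mu}(b^{-n}\lambda)|^2\le B\,b^{n\alpha}\|h\|^2.
\end{equation}

Take $\varphi\in C_c^\infty(0,1)$ which is non-zero in $L^2(\mu)$. Expanding $\varphi e_{-t}$ in a Fourier series on $[0,1]$ gives $\hat{\varphi\mu}(t)=\sum_k\hat\varphi(t-k)\hat\mu(k)$. Since $|\hat\varphi|\le C_1w$, the Cauchy--Schwarz inequality yields $|\hat{\varphi\mu}|^2\le C_2H_\mu$. The lower bound now follows from \eqref{eq_scaled} with $h=\varphi$.

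Next take $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. Then $\hat\mu=\hat\psi*\hat\mu$, and in the same way $|\hat\mu|^2\le C_3\,w*|\hat\mu|^2$. We also have $\sum_kw(t-k)w(k-y)\le C_4\,w(t-y)$, because one of $|t-k|$, $|k-y|$ is at least $|t-y|/2$. Hence
\[
H_\mu(t)\le C_5\int_\R w(y)\,|\hat\mu(t-y)|^2\,dy.
\]
The upper bound follows by applying \eqref{eq_scaled} with $h=e_y$ and integrating against $w(y)\,dy$.
\end{proof}

\subsection{}
We can now finish the proofs.

\begin{proof}[Proof of Theorem~\ref{thm_cantor}]
By Section~\ref{sec_suff}, only the necessity remains. Let $E(\Lambda)$ be a frame for $\mu_1+\dots+\mu_m$. The measures have different local dimensions, so they are mutually singular, and $E(\Lambda)$ is a frame for each of them.

Suppose that \eqref{eq_crit} fails for some $i$, and take $J'$ and $p_j$ from Lemma~\ref{lem_mean}. By \eqref{eq_mean} and H\"older's inequality, applied to the double sum over $\lambda$ and $k$,
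\[
\sum_{\lambda\in\Lambda}H_{\mu_i}(b^{-n}\lambda)\le\prod_{j\in J'}\Big(\sum_{\lambda\in\Lambda}H_{\mu_j}(b^{-n}\lambda)\Big)^{p_j}.
\]
Lemma~\ref{lem_count} then gives $b^{n\alpha_i}\le Cb^{n\bar\alpha}$ for all $n$. Hence $\alpha_i\le\bar\alpha$, contrary to Lemma~\ref{lem_strict}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_bern}]
We know that $\nu_b$ has a Fourier frame exactly when $b$ is even. By Theorem~\ref{thm_cantor} we may therefore assume that $m\ge2$ and all the $b_j$ are even, and we must decide when \eqref{eq_crit} holds. We have
\[
|\hat\nu_b(t)|=\prod_{l\ge1}|\cos(\pi tb^{-l})|,
\]
and this vanishes if and only if $2tb^{-l}$ is an odd integer for some $l\ge1$. If $b_j$ is a power of $b_i$ with $j\ne i$, then $|\hat\nu_{b_i}|\le|\hat\nu_{b_j}|$, so \eqref{eq_crit} fails.

Conversely, suppose that \eqref{eq_crit} fails for $i$, and take $j\in J'$ as in Lemma~\ref{lem_mean}. Since $j\in J$, we can write $b_i=r^p$ and $b_j=r^q$ with $p,q\in\N$ and an even integer $r$. As $\hat\nu_{b_j}(b_j/2)=0$, it follows from \eqref{eq_mean} that $\hat\nu_{b_i}(b_j/2)=0$. Thus $r^{q-pl}$ is an odd integer for some $l\ge1$. This means that $q=pl$, that is, $b_j=b_i^l$.
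\end{proof}

% ========================================================================

\section{Open problems}

\subsection{}
Theorem~\ref{thm_dim} gives orthonormal bases for measures which are built for the purpose, while Theorem~\ref{thm_cantor} gives redundant frames for self-similar ones. We do not know whether a sum of two self-similar measures on $\R$ of different dimensions can have an orthogonal basis of exponentials, or even a Riesz basis. Does $\nu_4+\nu_6$ have one?

\subsection{}
The sufficiency proof in Theorem~\ref{thm_cantor} does not use the assumption that the dimensions are different, but the necessity proof does. What is the criterion when some of the dimensions coincide? The simplest case is the sum of a Cantor measure and its reflection.

% ========================================================================

\end{document}
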